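# Persistent homology in dimension linear in the doubling dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lotz showed that persistent homology can be approximated within a factor $1+\varepsilon$ in dimension $O(w^2/\varepsilon^2)$, where $w$ is the Gaussian width of the normalized differences of the data. We obtain dimension $O(k\varepsilon^{-2}\log(1/\varepsilon))$, where $k$ is the doubling dimension, using a nonlinear map and an explicit change of the scale parameter. One always has $k=O(w^2)$, and $k$ can be bounded while $w^2$ is as large as the ambient dimension. For interleavings of filtrations the bound is optimal up to the logarithm. The underlying embedding theorem also solves the sharp Lang–Plaut problem for snowflakes.

## 1. Introduction

For a finite Euclidean set $X$, the Čech complex at scale $r$ consists of the subsets whose smallest enclosing ball has radius at most $r$. The Vietoris–Rips complex consists of the subsets of diameter at most $2r$.

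The *doubling dimension* $\operatorname{ddim}(M)$ is the least $k\ge1$ such that every subset of $M$ of finite diameter $D$ is covered by at most $2^k$ sets of diameter at most $D/2$. It does not increase on passing to subsets, and it agrees up to a constant factor with the definition by balls. All implicit constants are absolute.

### Previous results

Sheehy [13] and Kerber–Raghvendra [9] showed that a random projection to dimension $O(\varepsilon^{-2}\log|X|)$ preserves persistent homology within a factor $1+\varepsilon$. For $X\subset M$, Lotz [11, Theorem 1.1] replaced $\log|X|$ by $w_M^2$, where, for a standard Gaussian vector $g$,
$$w_M=\mathbb E\sup_{x\ne y\in M}\Big\langle g,\frac{x-y}{|x-y|}\Big\rangle .$$
In terms of $k=\operatorname{ddim}(M)$ his bound is $O(\Delta^2k/\varepsilon^2)$, where $\Delta$ is the ratio of the largest to the smallest distance [11, Proposition 5.1]. Later work treats the $k$-distance [2] and kernel distances [4].

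The known low-distortion embeddings whose dimension depends only on $k$ concern *snowflakes* $|x-y|^\alpha$. Put $\tilde\alpha=\min(\alpha,1-\alpha)$. For distortion $1+\varepsilon$, Gottlieb–Krauthgamer [6] obtained dimension $\tilde O(k^2\varepsilon^{-4}\tilde\alpha^{-2})$. Bartal–Recht–Schulman [3] improved this to $\tilde O(k\varepsilon^{-3}\tilde\alpha^{-2})$; see [6, §1.2]. Our application to Čech complexes needs $1-\alpha=O(\varepsilon)$, where this bound is at best $\tilde O(k\varepsilon^{-5})$.

Even for fixed $\alpha$ and constant distortion, the best known dimension was $O(k\log k)$ [3]. Whether $O(k)$ suffices is the *sharp Lang–Plaut problem for snowflakes*, stated by Naor and Ren in September 2026 [12, §1.1].

### New results

**Theorem 1.** *Let $M$ be a subset of Hilbert space with $\operatorname{ddim}(M)\le k$. Let $0<\varepsilon\le1/2$ and $\alpha=1-\varepsilon/2$. There is an injective map $f:M\to\mathbb R^m$, with*
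$$m=O\big(k\,\varepsilon^{-2}\log(1/\varepsilon)\big),$$
*such that for every finite $X\subset M$ and every $r>0$,*
$$\mathcal K_{r/(1+\varepsilon)}(X)\subseteq\mathcal K_{r^\alpha}(f(X))\subseteq\mathcal K_{(1+\varepsilon)r}(X).\tag{1}$$
*Here $\mathcal K$ is the Čech or the Vietoris–Rips complex, and $X$ is identified with $f(X)$.*

*Consequently the modules $r\mapsto H_*(\mathcal K_r(X))$ and $r\mapsto H_*(\mathcal K_{r^\alpha}(f(X)))$ are multiplicatively $(1+\varepsilon)$-interleaved, for the Čech, Vietoris–Rips and Delaunay filtrations.*

Thus raising the endpoints of the bars of $f(X)$ to the power $1/\alpha$ recovers the barcode of $X$ within a factor $1+\varepsilon$, in all degrees and at all scales. The main work is the following theorem.

**Theorem 2.** *Let $M,k,\varepsilon$ be as above, and let $0<\alpha\le1-\varepsilon$. There is a map $f:M\to\mathbb R^m$, with $m=O(\alpha^{-1}k\varepsilon^{-2}\log(1/\varepsilon))$, such that*
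$$(1+\varepsilon)^{-1}|x-y|^\alpha\le|f(x)-f(y)|\le(1+\varepsilon)|x-y|^\alpha\qquad(x,y\in M).$$

For fixed $\alpha$ and $\varepsilon$ the dimension is $O(k)$, which answers the question in [12]. The next proposition compares Theorem 1 with Lotz's theorem and with lower bounds.

**Proposition 3.**

*(a) If $|M|\ge2$, then $\operatorname{ddim}(M)=O(w_M^2)$.*

*(b) There is $M\subset\mathbb R^d$ with $\operatorname{ddim}(M)=O(1)$ and $w_M^2\ge d-1$, on which no linear map of rank less than $d$ satisfies (1).*

*(c) Let $k$ be an integer and $2^{-k/3}\le\varepsilon\le\varepsilon_0$, where $\varepsilon_0>0$ is absolute. For any $\alpha\in[1/2,1]$, achieving (1) for all $M$ with $\operatorname{ddim}(M)\le k$ requires $m=\Omega(k/\varepsilon^2)$.*

So our dimension never exceeds Lotz's by more than a factor $O(\log(1/\varepsilon))$, and it can be smaller by an unbounded factor.

There are trade-offs. Our map depends on the model $M$, though not on the sample $X$, and we do not claim an efficient algorithm for it. It is nonlinear, as (b) requires. The scale parameter is changed: the statement with $\alpha=1$ would be a strong form of the original Lang–Plaut problem [10], which we do not address. We do not know whether the logarithm is needed.

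### Method

We add Gaussian maps at finer and finer scales. Summing over scales goes back to Assouad, and Gaussian kernels are used in [3, 6]. There are two new ingredients.

- **A local lemma for Gaussian fields (Lemma 4).** It replaces padded decompositions, which cost a factor $\log k$. Its proof follows the pattern of the multiscale arguments of Fröhlich–Spencer and Gács.
- **Feedback (Lemma 5).** Errors would ordinarily accumulate over about $1/\varepsilon$ scales. We choose the covariance of each new map to cancel earlier errors, in the spirit of Nash's $C^1$ embedding theorem. The correction is found by minimax and a variant of Maurey's sampling argument.

## 2. Proofs of Theorem 1 and Proposition 3

**Proof of Theorem 1 from Theorem 2.** Apply Theorem 2 with exponent $\alpha=1-\varepsilon/2$ and accuracy $\varepsilon/20$. By minimax, the enclosing radius of a finite set $S$ satisfies
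$$\rho(S)^2=\min_c\max_\lambda\sum_x\lambda_x|x-c|^2=\max_\lambda\tfrac12\sum_{x,y}\lambda_x\lambda_y|x-y|^2,$$
where $\lambda$ ranges over probability vectors on $S$. This variance identity is also the basis of [11, §4].

Write $\rho=\rho(S)>0$. Jensen's inequality gives the upper bound, and $|x-y|\le2\rho$ gives the lower bound, in
$$2^{2\alpha-2}\rho^{2\alpha}\le\max_\lambda\tfrac12\sum_{x,y}\lambda_x\lambda_y|x-y|^{2\alpha}\le\rho^{2\alpha}.$$
Hence
$$\big|\log(\rho(f(S))/\rho^\alpha)\big|\le\tfrac\varepsilon2\log2+\tfrac\varepsilon{20}\le\alpha\log(1+\varepsilon).$$
This is (1) for Čech complexes. The case $|S|=2$ gives (1) for Vietoris–Rips complexes. Inclusions commute, so they induce the interleavings. By the persistent nerve lemma, the Delaunay and Čech filtrations have isomorphic persistence modules (see [11, §2]). ∎

**Proof of Proposition 3.** (a) Let $S\subset M$ be finite, with pairwise distances in $(D/4,D]$. Sudakov's inequality gives
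$$cD\sqrt{\log|S|}\le\mathbb E\sup_{x,y\in S}\langle g,x-y\rangle\le Dw_M.$$
So every subset of diameter $D$ is covered by $e^{O(w_M^2)}$ balls of radius $D/4$. Also $w_M^2\ge2/\pi$.

(b) Compare [8, Remark 4.1]. Let $(u_i)$ be dense in the unit sphere and put $M=\{10ie_1,\ 10ie_1+u_i:i\ge1\}$. This set lies within distance $1$ of a line, and its subsets of diameter less than $8$ have at most two points. Hence $\operatorname{ddim}(M)=O(1)$. We have $w_M=\mathbb E|g|\ge\sqrt{d-1}$. A linear map with a nonzero kernel contracts some pairs at distance $1$ arbitrarily strongly.

(c) Let $F(n,m,\varepsilon)$ be the number of bits needed to encode, within additive error $\varepsilon$, all squared distances among $n$ points of the unit ball of $\mathbb R^m$. For $n^{-0.49}\le\varepsilon\le0.1$ and $\varepsilon^{-2}\log n\le n$, Alon and Klartag [1, Theorem 1.1] prove
$$F(n,n,\varepsilon)=\Theta\Big(\frac{n\log n}{\varepsilon^2}\Big),\qquad F(n,m,\varepsilon)=\Theta\Big(nm\log\Big(2+\frac{\log n}{\varepsilon^2m}\Big)\Big),$$
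the latter for $\log n\le m\le\varepsilon^{-2}\log n$.

Take $n=2^k$, so every $n$-point set has doubling dimension at most $k$. Applied to edges, (1) gives
$$(|x-y|/2)^2=(1+O(\varepsilon))\,(|f(x)-f(y)|/2)^{2/\alpha}.$$
If $X$ lies in the unit ball, so does a translate of $f(X)/3$. Therefore $F(n,n,O(\varepsilon))\le F(n,m,\varepsilon)$. By monotonicity in $m$ and the two estimates, $m=\Omega(\varepsilon^{-2}\log n)$. ∎

## 3. Tools

An *$r$-net* is a maximal subset with pairwise distances greater than $r$. If $\operatorname{ddim}(X)\le k$ and $N$ is an $r$-net of $X$, then
$$|N\cap B(x,R)|\le(4R/r)^k\qquad(R\ge r).\tag{2}$$

For operators, $\|\cdot\|$ is the Hilbert–Schmidt norm. A *Gaussian operator* $G:H\to\mathbb R^m$ has as its coordinates $m$ independent isonormal processes on the Hilbert space $H$, divided by $\sqrt m$. On a finite-dimensional subspace it is a matrix with independent $N(0,1/m)$ entries. Gaussian concentration gives
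$$\mathbb P(|Gz|>t\|z\|)\le e^{-mt^2/8}\qquad(t\ge2).\tag{3}$$
For $Y:H\to\mathbb R^m$ and a symmetric finite-rank $Z$ with $\|Z\|\le m/8$,
$$\log\mathbb E\exp\big(\langle G,Y\rangle+\operatorname{tr}GZG^*-\operatorname{tr}Z\big)\le(\|Y\|^2+4\|Z\|^2)/m.\tag{4}$$
To see this, apply Cauchy–Schwarz, diagonalize $Z$, and use $\mathbb Ee^{a(g^2-1)}\le e^{2a^2}$ for $|a|\le1/4$.

### 3.1 A local lemma for Gaussian fields

Let $X$ be finite with $\operatorname{ddim}(X)\le k$. Suppose that seminorms $\|\cdot\|_U$, $U\subset X$, are given on the maps $X\to\mathbb R^m$. Assume that $\|g\|_U$ increases with $U$, depends only on $g|_U$, and satisfies
$$\|\varphi g\|_U\le\big(\max_U|\varphi|+\operatorname{Lip}\varphi\big)\|g\|_U\qquad(\varphi:X\to\mathbb R).\tag{5}$$

**Lemma 4.** *Let $R_0$ exceed a suitable absolute constant. Let $h:X\to\mathbb R^m$ be a centered Gaussian random map such that, for all $R\ge R_0$ and $x,y\in X$:*

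*(L1) $\mathbb P(\|h\|_{B(x,2R)}>R^{1/8})\le R^{-40k}$.*

*(L2) If $|x-y|>8R$, there are independent random maps $h^x,h^y$ with $\mathbb P(\|h-h^z\|_{B(z,2R)}>R^{-1/8})\le R^{-40k}$ for $z=x,y$.*

*Let $Z_0$ be an $R_0$-net, and let $\mathcal G_x$, $x\in Z_0$, be Borel sets of maps with $\mathbb P(h\notin\mathcal G_x)\le R_0^{-21k}$. Then there is a single map $g$ whose distance from $\mathcal G_x$ in $\|\cdot\|_{B(x,2R_0)}$ is $O(R_0^{-1/8})$ for every $x\in Z_0$.*

*Proof.* Put $R_{n+1}=R_n^{3/2}$ and choose $R_n$-nets $Z_n$. Let $d_{n,y}$ denote distance in $\|\cdot\|_{B(y,2R_n)}$. When passing between levels $n$ and $n+1$, write $R=R_n$ and $a=R^{-1/8}$. Let $\Theta$ be an $R^{-1/4}$-dense subset of $[0,\pi/2]$ that contains both endpoints and has at most $R$ elements.

*Going up.* We construct sets $\mathcal G_{n,y}$, $y\in Z_n$, with
$$\mathbb P(h\notin\mathcal G_{n,y})\le R_n^{-20k},\qquad\|g\|_{B(y,2R_n)}\le R_n^{1/8}\ \text{ for }g\in\mathcal G_{n,y}.\tag{6}$$
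For $n=0$, intersect $\mathcal G_y$ with the norm condition and use (L1).

Given level $n$, let $h'$ be an independent copy of $h$. Let $\mathcal S_y$ be the set of maps $g$ such that
$$\mathbb P\big(\cos\theta\,g+\sin\theta\,h'\in\mathcal G_{n,y}\text{ for all }\theta\in\Theta\big)\ge1-R^{-2k}.$$
Taking $\theta=0$ shows $\mathcal S_y\subset\mathcal G_{n,y}$. Since $\cos\theta\,h+\sin\theta\,h'$ has the law of $h$, Markov's inequality gives $\mathbb P(h\notin\mathcal S_y)\le R^{-17k}$.

For $x\in Z_{n+1}$, let $\mathcal G_{n+1,x}$ consist of the maps $g$ that satisfy the norm condition in (6) at level $n+1$ and for which
$$\{y\in Z_n\cap B(x,\tfrac32R_{n+1}):d_{n,y}(g,\mathcal S_y)>2a\}$$
has diameter at most $8R$.

Suppose $|y-y'|>8R$, and take $h^y,h^{y'}$ from (L2). Then $\mathbb P(d_{n,y}(h^y,\mathcal S_y)>a)\le R^{-17k}+R^{-40k}$, and likewise for $y'$. By independence, the probability that both points belong to the displayed set for $g=h$ is at most
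$$(R^{-17k}+R^{-40k})^2+2R^{-40k}\le2R^{-34k}.$$
There are at most $R^{2k}$ pairs, by (2). So the total failure probability is at most $2R^{-32k}+R^{-60k}\le R^{-30k}=R_{n+1}^{-20k}$. This proves (6).

*Going down.* For large $n$, the net $Z_n$ is a single point $x$, and we start with any element of $\mathcal G_{n,x}$. Suppose that $d_{n+1,x}(g,\mathcal G_{n+1,x})\le t\le1$ for all $x\in Z_{n+1}$. We construct $\tilde g$ with
$$d_{n,y}(\tilde g,\mathcal G_{n,y})\le t+O(a)\qquad(y\in Z_n).\tag{7}$$
Since $\sum_nR_n^{-1/8}=O(R_0^{-1/8})$, iteration proves the lemma.

Call $y\in Z_n$ *bad* if $d_{n,y}(g,\mathcal S_y)>t+2a$. Two bad points at distance at most $R_{n+1}/2$ lie in a common ball $B(x,\frac32R_{n+1})$ with $x\in Z_{n+1}$. By the definition of $\mathcal G_{n+1,x}$, their distance is then at most $8R$. So the bad points form clusters of diameter at most $8R$, at mutual distances greater than $R_{n+1}/2$. For each non-bad $y$, choose $g_y\in\mathcal S_y$ with $d_{n,y}(g,g_y)\le t+3a$.

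Put $w=R^{5/4}$, and choose a point $z$ in each cluster. The set $Z_n\cap B(z,3w)$ has at most $R^k$ points. A union bound therefore gives a realization $h_z$ of $h$ such that, for every $y$ in this set:

- if $y$ is bad, then $h_z\in\mathcal G_{n,y}$;
- otherwise, $\cos\theta\,g_y+\sin\theta\,h_z\in\mathcal G_{n,y}$ for all $\theta\in\Theta$.

Let $\theta_z:X\to[0,\pi/2]$ be $(2/w)$-Lipschitz, equal to $\pi/2$ on $B(z,w)$, and zero outside $B(z,2w)$. Define $\tilde g=\cos\theta_z\,g+\sin\theta_z\,h_z$ on the disjoint balls $B(z,4w)$, and $\tilde g=g$ elsewhere.

If $y$ lies in no ball $B(z,3w)$, then $\tilde g=g$ on $B(y,2R)$ and $y$ is not bad. If $y$ is bad, then $\tilde g=h_z$ on $B(y,2R)$. In both cases (7) holds.

In the remaining case, choose $\theta\in\Theta$ closest to $\theta_z(y)$. On $B(y,2R)$,
$$\tilde g-(\cos\theta\,g_y+\sin\theta\,h_z)=\cos\theta\,(g-g_y)+(\cos\theta_z-\cos\theta)g+(\sin\theta_z-\sin\theta)h_z .$$
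By (6), both $g$ and $h_z$ have seminorm $O(R^{1/8})$ on this ball. By (5), the last two terms have seminorm $O(R^{-1/4}R^{1/8})=O(a)$. This proves (7). ∎

### 3.2 The correction lemma

Fix $0<\gamma\le1/2$ and put $L=12/\gamma$. Let $\mathcal T$ be a finite set. Suppose that each $T\in\mathcal T$ carries a real number $E_T$, a number $D_T\ge1$, and a vector $C_T$ in a Euclidean space. For a nonempty sequence $S=(T_1,\dots,T_s)$ put
$$E_S=\sum_iE_{T_i},\qquad C_S=\sum_iC_{T_i},\qquad D_S=1+\sum_iD_{T_i}.$$
For both elements and sequences write $P=\|C\|^2+D$. Call $S$ *admissible* if $s=1$ or $P_S\le5L^2$.

**Lemma 5.** *Let $b\ge1$, and suppose that*
$$\sum_{S\text{ admissible}}e^{b[E_S-(1-\gamma)P_S]}\le e^b.$$
*Then there is $A$ with $\|A\|\le6$ and*
$$\sum_{T\in\mathcal T}e^{b[E_T-\langle A,C_T\rangle-P_T]}\le1.$$

*Proof.* Call $T$ *small* if $P_T\le L^2$. The sequences of length one give $\sum_Te^{b[E_T-(1-\gamma)P_T]}\le e^{2b}$. If $T$ is not small and $\|A\|\le6$, then
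$$-\langle A,C_T\rangle-\gamma P_T\le-\gamma P_T/2\le-72/\gamma.$$
So these elements contribute at most $e^{-70/\gamma}\le1-e^{-\gamma/2}$. It suffices to make the contribution of the small elements at most $e^{-b\gamma/2}$.

We use the Gibbs formula $\log\sum_Te^{x_T}=\max_p(\mathbb E_px+H(p))$, where $H$ is entropy. By this formula and the minimax theorem, it suffices to prove, for every probability distribution $p$ on the small elements, that
$$F:=\mathbb E_pE+H(p)/b\le\bar P+6\|\mu\|-\gamma/2,\tag{8}$$
where $\mu=\mathbb E_pC$ and $\bar P=\mathbb E_pP\ge1$.

Choose a unit vector $\nu$ with $\mu=\|\mu\|\nu$. Draw independent samples from $p$, and stop as soon as the sequence $S$ drawn so far satisfies
$$\langle C_S,\nu\rangle\ge1\quad\text{or}\quad P_S-1\ge L^2.$$
The stopping time is bounded, since $D_T\ge1$. Let $t$ be its mean. The stopped sequence has $\|C_S\|\le2L$ and $P_S\le1+4L^2$, so it is admissible.

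Wald's identity gives $\mathbb EE_S=t\,\mathbb E_pE$, $\mathbb EC_S=t\mu$ and $H(S)=tH(p)$. Before each draw, the current sum of vectors has inner product at most $\|\mu\|$ with $\mu$. Expanding the square one draw at a time therefore gives
$$\mathbb EP_S\le1+t(\bar P+2\|\mu\|).\tag{9}$$
The hypothesis and the Gibbs formula give $tF-(1-\gamma)\mathbb EP_S\le1$. Hence
$$F\le(1-\gamma)\bar P+2\|\mu\|+2/t.\tag{10}$$

Let $q=\mathbb P(\langle C_S,\nu\rangle<1)$. By the stopping rule and (9), $qL^2\le t(\bar P+2\|\mu\|)$. Also $t\|\mu\|=\mathbb E\langle C_S,\nu\rangle\ge1-3Lq$. Thus
$$1/t\le\|\mu\|+\tfrac3L(\bar P+2\|\mu\|)\le2\|\mu\|+\gamma\bar P/4.$$
Substituting in (10) proves (8). ∎

### 3.3 Interpolating and realizing corrections

The next lemma is a localized relative of Kirszbraun's theorem.

**Lemma 6.** *Let $N$ be an $r$-net of a finite set $X\subset\mathbb R^d$. Let $a_v$, $v\in N$, be Euclidean vectors of norm at most $1$. There are probability vectors $\lambda(x)$ on $N$, for $x\in X$, such that $x\mapsto\sum_v\lambda_v(x)a_v$ is $(4/r)$-Lipschitz and $\sum_v\lambda_v(x)|v-x|^2\le3r^2$.*

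*Proof.* Take $r=1$. Put $s_v=a_v/4$, $\bar v=\sum\lambda_vv$ and $\bar s=\sum\lambda_vs_v$. Let $\lambda(x)$ minimize
$$\begin{aligned}Q_x(\lambda)&=\sum\lambda_v|v-x|^2+|\bar v-x|^2-\sum\lambda_v|s_v-\bar s|^2\\&=\sum\lambda_v(|v|^2-|s_v|^2)+|\bar v|^2+|\bar s|^2-4\langle x,\bar v\rangle+2|x|^2.\end{aligned}$$
A point mass shows that the minimum is at most $2$. Since $|s_v-s_{v'}|\le|v-v'|/2$, the variance of $s_v$ is at most a quarter of the variance of $v$. So $\frac34\sum\lambda_v(x)|v-x|^2\le2$.

Let $\Delta$ denote the difference between quantities at $x'$ and at $x$. Since $Q_x$ is quadratic, minimality gives
$$Q_x(\lambda(x'))-Q_x(\lambda(x))\ge|\Delta\bar v|^2+|\Delta\bar s|^2.$$
Adding the symmetric inequality gives $|\Delta\bar v|^2+|\Delta\bar s|^2\le2\langle\Delta x,\Delta\bar v\rangle$. Hence $|\Delta\bar s|\le|\Delta x|$. ∎

For $x\in\mathbb R^d$ and $\frac12I\preceq\Sigma\preceq\frac32I$, let $p$ be the density of $N(x,\Sigma^{-1})$. Put $\psi(x,\Sigma)=2\sqrt p\in L^2(\mathbb R^d)$. These functions generate the nonstationary Gaussian kernels of Higdon and Paciorek.

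**Lemma 7.** *The following hold with constants independent of $d$.*

*(i) $\|\psi\|=2$, and $\psi$ is $O(1)$-Lipschitz.*

*(ii) The partial derivative $J=\partial_x\psi$ satisfies $J^*J=\Sigma$. It is $O(1)$-Lipschitz in $(x,\Sigma)$ when $J$ is measured in operator norm.*

*(iii) If a fixed half-space $H$ has distance at least $R$ from $x$, then $\mathbf 1_H\psi$ and its derivatives in unit directions have norm $O(e^{-cR^2})$ at $(x,\Sigma)$.*

*Proof.* Write $\zeta=\xi-x$, where $\xi$ is the integration variable. The derivative of $\psi$ in direction $(u,\Gamma)$ is $s\sqrt p$, where
$$s=\langle u,\Sigma\zeta\rangle+\tfrac12\big(\operatorname{tr}\Sigma^{-1}\Gamma-\langle\zeta,\Gamma\zeta\rangle\big),\qquad\mathbb E_ps^2=\langle u,\Sigma u\rangle+\tfrac12\|\Sigma^{-1/2}\Gamma\Sigma^{-1/2}\|^2.$$
This gives (i) and $J^*J=\Sigma$. Since $s$ is a Gaussian polynomial of degree two, $\mathbb E_ps^4\le81(\mathbb E_ps^2)^2$.

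The derivative of $Jv=\langle v,\Sigma\zeta\rangle\sqrt p$ in the same direction is
$$\big(\langle v,\Gamma\zeta\rangle-\langle v,\Sigma u\rangle+\tfrac12\langle v,\Sigma\zeta\rangle s\big)\sqrt p.$$
By Cauchy–Schwarz its norm is $O(|v|(|u|+\|\Gamma\|))$, which proves (ii). Part (iii) follows from $\mathbb P_p(H)\le e^{-R^2/4}$ and $\mathbb E_p(s^2\mathbf 1_H)\le9\,\mathbb E_ps^2\,\mathbb P_p(H)^{1/2}$. ∎

## 4. Proof of Theorem 2

Choose large absolute constants $K_1$ and $K_2$, and then let $\eta>0$ be smaller than a suitable absolute constant. Implicit constants in the error estimates do not depend on $K_1,K_2$. Put
$$\delta=\eta^{10},\qquad b=K_1k\log(1/\eta),\qquad m=\lceil K_2b/\eta^2\rceil,\qquad\gamma=\eta/4.$$
Define $\beta\in(0,\eta]$ by $\delta^{3\beta}=\sqrt{1-\eta}$.

**Claim.** *Every finite $X\subset\mathbb R^d$ with $\operatorname{ddim}(X)\le k$ has a map $f:X\to\mathbb R^m$ with*
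$$|f(x)-f(y)|=(1+O(\eta))\,|x-y|^{1-\beta}.\tag{11}$$

The claim implies Theorem 2. Take $\eta=c\varepsilon$ and $a=\alpha/(1-\beta)\le1$. By Schoenberg's theorem [14], $(X,|x-y|^a)$ is isometric to a Euclidean set. Its doubling dimension is at most $k\lceil1/a\rceil\le2k/\alpha$, and we apply the claim to it. For infinite $M$, normalize the maps to vanish at a base point. The value at each point then lies in a fixed compact ball, and Tychonoff's theorem passes from finite subsets to $M$.

We now prove the claim. By scaling, assume $\operatorname{diam}X\le1$.

### 4.1 Chords and tests

Put $r_j=\delta^{3j}$, and choose nested $r_j$-nets $N_j$ for $j\ge0$. Then $N_0$ is a single point. Fix $j_*$ such that $r_{j_*}$ is less than every positive distance in $X$.

A *chord of level $j$* is a pair $e=(x,y)$ of points of $N_{j+3}$ with $r_{j+1}<|x-y|\le r_j$. Write
$$u_e=\frac{x-y}{|x-y|},\qquad\nabla_ef=\frac{f(x)-f(y)}{|x-y|}.$$

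A *node of level $j\le j_*$* is a point $v\in N_j$ labelled by $j$. It *owns* the chords of level $j$ whose first endpoint lies in $B(v,r_j)$. Its *children* are the nodes of level $j+1$ in $B(v,r_j/\delta)$. Every chord has an owner, and every node of positive level has at least one parent.

Define *tests* by downward induction on the level. A test at $v$ is one of the following.

- A pair $(\sigma,e)$, where $\sigma=\pm1$ and $v$ owns $e$. It has $D=1$ and $C=\sigma\,u_e\otimes u_e$.
- A *bundle at a child $c$ of $v$*: an admissible sequence of tests at $c$, labelled by $c$. Admissibility, $C$ and $D$ are as in §3.2, in the space of symmetric matrices.

So a test $T$ is a labelled plane tree with $D_T$ vertices whose leaves are signed chords. Let $n_T$ be its number of leaves, and put $P_T=\|C_T\|^2+D_T$. Admissibility and induction give
$$n_T+\|C_T\|^2\le5L^2=O(\eta^{-2}).\tag{12}$$
By (2), a node has at most $\eta^{-O(k)}$ children and owned chords. There are at most $4^t$ plane trees with $t$ vertices. For large $K_1$, therefore,
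$$\sum_{T\text{ at }v}e^{-bD_T/4}\le\tfrac14.\tag{13}$$

For $f:X\to\mathbb R^m$ define, summing over the leaves of $T$,
$$E_T(f)=\frac{12}\eta\sum\sigma\big(|\nabla_ef|^2-1\big),\qquad Y_T(f)=\sum\sigma\,\nabla_ef\otimes u_e,\qquad V_T(f)=\frac{\|Y_T(f)\|^2}{1+\|C_T\|^2}.$$

We construct maps $f_0,\dots,f_{j_*}$ with the following two invariants. For every node $v$ of level $j$ there is a symmetric matrix $A_v$, with $\|A_v\|\le6$, such that
$$\sum_{T\text{ at }v}\exp\big(b[E_T(f_j)-\langle A_v,C_T\rangle-P_T]\big)\le1,\tag{I1}$$
$$\sum_{T\text{ at }v}\exp\big(\tfrac m{16}(V_T(f_j)-20)-bD_T\big)\le1.\tag{I2}$$

We record their consequences. Applying (I1) to the tests $(\pm1,e)$ gives
$$\big||\nabla_ef_j|^2-1\big|\le\eta\quad\text{for every chord $e$ of level }j.\tag{14}$$
Next, (I2) gives $V_T(f_j)\le20+16\eta^2D_T$. With (12), this yields
$$\|Y_T(f_j)\|^2=O(P_T),\qquad|\nabla_ef_j|^2=O(D_T)\ \text{ for each leaf $e$ of }T.\tag{15}$$
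For the second estimate, apply the first to the path in $T$ ending at that leaf. This path is itself a test.

**The initial map.** Take $f_0=G|_X$, with $G$ a Gaussian operator on $\mathbb R^d$, and take $A_v=0$ at the root. Apply (4) with $Z=12bC_T/\eta$ and with $Z=mC_T^2/(16(1+\|C_T\|^2))$. For large $K_2$ both choices are allowed, by (12), and they give
$$\mathbb Ee^{bE_T(f_0)}\le e^{b\|C_T\|^2},\qquad\mathbb Ee^{mV_T(f_0)/16}\le e^{m/8}.$$
By (13), each sum in (I1) and (I2) has expectation at most $1/4$. So some realization satisfies both.

### 4.2 The next random map

Suppose that $f_j$ has been constructed, with $j<j_*$. In §§4.2–4.4, divide both $X$ and $f_j$ by $\delta r_j$. This changes no $\nabla_ef_j$ and no test. In these units $r_{j+i}=\delta^{3i-1}$.

Apply Lemma 6 to the matrices $A_v/6$, $v\in N_j$, and put
$$A(x)=\sum_v\lambda_v(x)A_v,\qquad\Sigma(x)=I-\frac{1-\eta}{12}A(x),\qquad\Psi(x)=\psi(x,\Sigma(x)).$$
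Then $\frac12I\preceq\Sigma\preceq\frac32I$, and $\Sigma$ is $2\delta$-Lipschitz. With a Gaussian operator $G$ on $L^2(\mathbb R^d)$, define
$$h=G\Psi,\qquad f'=\sqrt{1-\eta}\,f_j+\sqrt\eta\,h.$$
Write $z_e=\nabla_e\Psi$. Then $\nabla_eh=Gz_e$ and $\|z_e\|=O(1)$.

Fix a node $c$ of level $j+1$, and let $J$ be the partial derivative $\partial_x\psi$ at $(c,\Sigma(c))$. The leaves of bundles at $c$ have endpoints within distance $\sum_{i\ge1}r_{j+i}/\delta+2r_{j+1}\le2\delta$ of $c$. For these leaves, Lemma 7(i),(ii) gives
$$\|z_e-Ju_e\|=O(\delta),\qquad J^*J=\Sigma(c).\tag{16}$$

By Lemma 6, $\lambda(c)$ gives mass at most $3\delta^2$ to nodes that are not parents of $c$. So $A(c)$ is within $O(\delta^2)$ of a convex combination $\bar A$ of the matrices $A_v$ of the parents. For a bundle $S$ at $c$, put
$$U_S=E_S(f_j)-\langle\bar A,C_S\rangle-P_S,\qquad U'_S=\tfrac m{16}(V_S(f_j)-20)-bD_S.$$
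Every bundle at $c$ is a test at every parent of $c$. Hence (I1), convexity in $A$, and (I2) give
$$\sum_Se^{bU_S}\le1,\qquad\sum_Se^{U'_S}\le1.\tag{17}$$
Here and below, sums over $S$ run over the bundles at $c$.

### 4.3 Three likely events

**The first event.** By (12), (16) and the choice of $\Sigma$,
$$\begin{aligned}\mathbb EE_S(f')&=(1-\eta)E_S(f_j)+12\sum\sigma(\|z_e\|^2-1)\\&=(1-\eta)E_S(f_j)+12\langle\Sigma(c)-I,C_S\rangle+O(\delta n_S)\\&=(1-\eta)(U_S+P_S)+O(\eta^8).\end{aligned}$$
The centered variable $b(E_S(f')-\mathbb EE_S(f'))$ has the form in (4), with
$$Y=24b\sqrt{\tfrac{1-\eta}\eta}\sum\sigma\,\nabla_ef_j\otimes z_e,\qquad Z=12b\sum\sigma\,z_e\otimes z_e.$$
By (15) and (16), the first sum is within $O(\delta n_S\sqrt{D_S})$ of $Y_S(f_j)J^*$. The second is within $O(\delta n_S)$ of $JC_SJ^*$. So both sums have norm $O(\sqrt{P_S})$. Moreover $\|Z\|=O(b/\eta)\le m/8$, by (12).

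The right side of (4) is therefore $O(b^2P_S/(\eta m))=O(b\eta P_S/K_2)$. For large $K_2$ and small $\eta$ we obtain
$$\log\mathbb Ee^{bE_S(f')}\le b(1-\eta)(U_S+P_S)+b\eta P_S/8.$$
Hölder's inequality, (13) and (17) now give
$$\mathbb E\sum_Se^{b[E_S(f')-(1-\eta/2)P_S]}\le\sum_S\big(e^{bU_S}\big)^{1-\eta}\big(e^{-3bP_S/8}\big)^\eta\le1.$$
Thus, with probability at least $1-e^{-b}$,
$$\sum_Se^{b[E_S(f')-(1-\eta/2)P_S]}\le e^b.\tag{A}$$

**The second event.** Put $\kappa=1+\|C_S\|^2$ and $W=\sum\sigma\,z_e\otimes u_e$. By (16), $\|W\|\le\sqrt{3/2}\,\|C_S\|+O(\delta n_S)$, so $\|W\|^2\le2\kappa$. We have
$$Y_S(f')=\sqrt{1-\eta}\,Y_S(f_j)+\sqrt\eta\,GW.$$
Expand the squared norm and apply (4) with
$$Y=\frac{m\sqrt{\eta(1-\eta)}}{8\kappa}\,Y_S(f_j)W^*,\qquad Z=\frac{m\eta}{16\kappa}\,WW^*.$$
Here $\|Y\|^2/m\le m\eta V_S(f_j)/32$ and $\|Z\|\le\operatorname{tr}Z\le m\eta/8$. Hence
$$\log\mathbb Ee^{mV_S(f')/16}\le\tfrac m{16}\big[(1-\eta/2)V_S(f_j)+3\eta\big].$$
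The sum in (B) below therefore has expectation at most
$$e^{-7\eta m/16}\sum_S\big(e^{U'_S}\big)^{1-\eta/2}\big(e^{-bD_S/2}\big)^{\eta/2}\le e^{-7\eta m/16}\le e^{-2b}.$$
Thus, with probability at least $1-e^{-b}$,
$$\sum_S\exp\big(\tfrac m{16}(V_S(f')-20)-(1-\eta/4)bD_S\big)\le e^{-b}.\tag{B}$$

**The third event.** Let $e$ be a chord of level $j$. By (14), $\langle\nabla_ef_j,Gz_e\rangle$ is a centered Gaussian variable of variance $O(1/m)$. Together with (3), this shows that
$$|\nabla_eh|\le2\|z_e\|\quad\text{and}\quad|\langle\nabla_ef_j,\nabla_eh\rangle|\le\sqrt\eta\tag{C}$$
with probability at least $1-3e^{-\Omega(\eta m)}\ge1-e^{-b}$. By (14), condition (C) implies $|\nabla_ef'|^2=1+O(\eta)$.

### 4.4 Making the events hold everywhere

Give a chord of level $j+i$, $i\ge0$, the weight $\sqrt{i+1}$. Give a point $x$ the weight $\sqrt{i+1}$ for the least $i\ge0$ with $x\in N_{j+i+3}$. Let $\|g\|_U$ be the maximum of the numbers
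$$|g(x)|/\text{weight}(x),\qquad|\nabla_eg|/\text{weight}(e),$$
over the points of $U$ and the chords of level at least $j$ with endpoints in $U$. The endpoints of a chord weigh no more than the chord. So the product rule for differences gives (5).

Set $R_0=\delta^{-10}$ and let $R\ge R_0$. By (2), a ball $B(x,2R)$ contains at most $2(8R\delta^{-3i-8})^{2k}\le R^{4k(i+1)}$ points and chords of weight $\sqrt{i+1}$. Suppose that $\Psi':X\to L^2$ has norm and Lipschitz constant at most $a$ on this ball. Since $m\ge400k$, (3) gives
$$\mathbb P\big(\|G\Psi'\|_{B(x,2R)}>a\sqrt{\log R}\big)\le\sum_{i\ge0}R^{(4k-m/8)(i+1)}\le R^{-40k}.\tag{18}$$
Taking $\Psi'=\Psi$ proves (L1).

For (L2), split $\mathbb R^d$ along the bisector of $x$ and $y$ into half-spaces $H_x\ni x$ and $H_y\ni y$. The maps $h^x=G(\mathbf 1_{H_x}\Psi)$ and $h^y=G(\mathbf 1_{H_y}\Psi)$ are independent. Integrate Lemma 7(iii) along line segments in the parameters of $\psi$. This shows that $\mathbf 1_{H_y}\Psi$ has norm and Lipschitz constant $O(e^{-cR^2})$ on $B(x,2R)$. The same holds with $x$ and $y$ exchanged, so (18) proves (L2).

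For $x$ in an $R_0$-net, let $\mathcal G_x$ be the set of maps $h$ such that:

- $\|h\|_{B(x,2R_0)}\le1/\eta$;
- (A) and (B) hold at every node of level $j+1$ in $B(x,R_0)$;
- (C) holds for every chord of level $j$ starting in $B(x,R_0)$.

All chords involved lie in $B(x,2R_0)$. The first condition fails with probability at most $R_0^{-40k}$, by (18). There are $\eta^{-O(k)}$ other conditions, and each fails with probability at most $e^{-b}=\eta^{K_1k}$. For large $K_1$ the total is at most $R_0^{-21k}$.

Lemma 4 now gives a map $g_j$ which, on each of these balls $B(x,2R_0)$, is within $\delta$ of some $h\in\mathcal G_x$. Define
$$f_{j+1}=\sqrt{1-\eta}\,f_j+\sqrt\eta\,g_j.$$

We verify the invariants at a node $c$ of level $j+1$. Choose $x$ in the net with $c\in B(x,R_0)$, and let $f'$ be formed from the corresponding $h\in\mathcal G_x$. A leaf $e$ of a bundle $S$ at $c$ has weight at most $\sqrt{D_S}$. So, using (15),
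$$|\nabla_ef'|=O(\sqrt{D_S}/\eta),\qquad|\nabla_e(f_{j+1}-f')|\le\delta\sqrt{D_S}.$$
With (12), and for small $\eta$, these estimates give
$$|E_S(f_{j+1})-E_S(f')|=O(\delta\eta^{-2}n_SD_S)=O(\eta^6D_S)\le\eta P_S/4,$$
$$\tfrac m{16}|V_S(f_{j+1})-V_S(f')|=O(m\delta\eta^{-1}n_S^2D_S)=O(m\eta^5D_S)\le\eta bD_S/4.$$

The first estimate and (A) give
$$\sum_Se^{b[E_S(f_{j+1})-(1-\gamma)P_S]}\le e^b.$$
Lemma 5 supplies a matrix $A_c$ for which (I1) holds.

The second estimate and (B) give
$$\sum_S\exp\big(\tfrac m{16}(V_S(f_{j+1})-20)-bD_S\big)\le e^{-b}.$$
Restricting to the sequences $S=(T)$, for which $D_S=D_T+1$, proves (I2). This completes the induction.

In the original units, (C) and the norm condition also give
$$|\nabla_ef_{j+1}|=1+O(\eta)\ \text{ for chords of level }j,\qquad|g_j(x)|\le2\delta r_j/\eta\ \text{ for }x\in N_{j+3}.\tag{19}$$

### 4.5 The final map

Put $f=(1-\eta)^{-j_*/2}f_{j_*}$. For $j<j_*$,
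$$(1-\eta)^{(j+1)/2}f=f_{j+1}+\sqrt\eta\sum_{j<i<j_*}(1-\eta)^{-(i-j)/2}g_i.$$
Let $e=(x,y)$ be a chord of level $j$. For $i>j$, (19) gives $|\nabla_eg_i|\le4\eta^{-1}\delta^{1+3(i-j-1)}$. Therefore
$$|\nabla_ef|=(1+O(\eta))(1-\eta)^{-(j+1)/2}.$$
By the definition of $\beta$, the number $|x-y|^{-\beta}$ lies between $(1-\eta)^{-j/2}$ and $(1-\eta)^{-(j+1)/2}$. So (11) holds for chords.

It remains to treat arbitrary pairs. Any two distinct points of $N_{i+2}$ at distance at most $2r_i$ form a chord, of level at least $i-1$. Let $\pi_ix$ be a point of $N_i$ nearest to $x$. Then $\pi_ix$ and $\pi_{i+1}x$ either coincide or form a chord. Summing a geometric series gives
$$|f(x)-f(\pi_ix)|=O(r_i^{1-\beta}).$$

Now let $r_{j+1}<|x-y|\le r_j$. The points $\pi_{j+2}x$ and $\pi_{j+2}y$ form a chord, and $r_{j+2}\le\delta^3|x-y|$. Replacing $x,y$ by these points changes both $|f(x)-f(y)|$ and $|x-y|^{1-\beta}$ by at most $O(\delta)|x-y|^{1-\beta}$. Hence (11) holds for all pairs. This proves the claim and Theorem 2. ∎
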